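\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\ep{\varepsilon}
\def\p{\partial}
\def\vt{\vartheta}
\def\R{\mathbb R}
\def\cZ{\mathcal Z}
\def\cL{\mathcal L}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cM{\mathcal M}
\def\cE{\mathcal E}
\def\cC{\mathcal C}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Global uniform regularity and the ideal limit for the 3D incompressible MHD equations near a non-uniform equilibrium in curved pipes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global-in-time uniform regularity for the three-dimensional incompressible MHD equations with slip boundary condition when the viscosity and the resistivity, taken equal, vanish in every direction. The fluid fills an infinite pipe with straight ends, which may be bent, knotted and of varying cross-section. The equilibrium is the current-free magnetic field of the pipe. It is assumed to have no zero, but it need not be close to a constant. We show that small localized perturbations exist globally, are bounded in conormal and Lipschitz norms, and decay exponentially on bounded sets, uniformly down to zero dissipation, if and only if the linearized ideal system has no trapped mode. This condition is verified for sufficiently thin tubes around an arbitrary curve. As a consequence, the limit to ideal MHD holds for all time, with rates that do not depend on time.
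\end{abstract}

\tableofcontents

\section{Introduction}

In hot plasmas the viscosity and the resistivity are extremely small, and the magnetic field is typically organized in curved flux tubes. One therefore wants to know whether a background field controls a conducting fluid for all time when the field is not uniform, the wall is not flat and no dissipation is left in the limit. We study this question for the incompressible magnetohydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\left\{\begin{array}{ll}
\p_tu^\ep+u^\ep\cdot\nabla u^\ep+\nabla p^\ep=\ep\Delta u^\ep+b^\ep\cdot\nabla b^\ep&\text{in }\Omega,\\
\p_tb^\ep+u^\ep\cdot\nabla b^\ep=\ep\Delta b^\ep+b^\ep\cdot\nabla u^\ep&\text{in }\Omega,\\
\dv u^\ep=\dv b^\ep=0&\text{in }\Omega,
\end{array}\right.
\end{equation}
for the velocity $u^\ep$, the magnetic field $b^\ep$ and the total pressure $p^\ep$ in a domain $\Omega\subset\R^3$ with unit normal $n$. On the wall $\p\Omega$ we impose the slip condition
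\begin{equation}\label{bc}
u^\ep\cdot n=b^\ep\cdot n=0,\qquad n\times\curl u^\ep=n\times\curl b^\ep=0 .
\end{equation}
For $\ep=0$, \eqref{mhd} is the ideal MHD system, and only the first pair of conditions in \eqref{bc} is kept.

Our starting point is the work of Gao, Wu, Yao and Yin \cite{GWYY}. Building on \cite{WuZhu}, they obtained global uniform conormal estimates in the half space, under \eqref{bc} and near a constant field. In their limit the vertical viscosity and the horizontal resistivity vanish, while the other coefficients remain of order one and provide the integrability in time. A compressible result of the same kind is in \cite{GWX}. When all the dissipation vanishes, uniform estimates near a wall were obtained by Xiao, Xin and Wu \cite{XXW} and Meng and Wang \cite{MW} for MHD, and by Masmoudi and Rousset \cite{MR} and Ayd{\i}n and Kukavica \cite{AK} for the Navier--Stokes equations. As pointed out in \cite{GWYY}, that theory is local in time. It has to allow for a boundary layer \cite{IS}, because on a curved wall the inviscid flow does not preserve the second pair of conditions in \eqref{bc}; see \cite{BC}.

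Global results without dissipation go back to Bardos, Sulem and Sulem \cite{BSS}. They used the fact that, near a constant field, only Alfv\'en waves moving in opposite directions interact. He, Xu and Yu \cite{HXY} and Cai and Lei \cite{CL} made the theory uniform in $\ep$ in the whole space. The closest result to ours is that of Wei and Zhang \cite{WZ}. They treated a flat slab, where a reflection removes the boundary, allowed the two coefficients to differ, and raised the problem of inhomogeneous background fields. See also \cite{Xu} for thin flat slabs and \cite{JRZ} for unequal coefficients and a strong constant field. For non-constant fields there are linear results for the ideal system \cite{RZ} and nonlinear results with a fixed viscosity \cite{CHZ}. We know of no global nonlinear result which is uniform in the whole dissipation and allows either a curved wall or a non-constant field. Here we allow both.

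Let $D\subset\R^2$ be a bounded smooth domain. We call $\Omega=\Psi(\R\times D)$ a \emph{pipe} if $\Psi:\R\times\overline D\to\R^3$ is a smooth embedding and, for some $R_0>0$,
\[
\Psi(\ell,\cdot)=\Psi(\pm R_0,\cdot)+(\ell\mp R_0)e_\pm\qquad\text{for }\pm\ell\ge R_0,
\]
where $e_\pm$ are unit vectors and $D_\pm=\Psi(\pm R_0,D)$ lies in a plane orthogonal to $e_\pm$. Every pipe carries a unique field
\[
B=\nabla\phi,\qquad \dv B=0,\qquad B\cdot n=0,
\]
such that $B-e_\pm/|D_\pm|$ is square integrable in the two ends. The pair $(0,B)$ solves \eqref{mhd}--\eqref{bc} for every $\ep\geq0$, and the matrix $S=\nabla B$ is symmetric. Our first assumption is
\begin{equation}\tag{H1}\label{H1}
B\ne0\quad\text{on }\overline\Omega .
\end{equation}
The Els\"asser perturbations $z^\pm=u^\ep\pm(b^\ep-B)$ are divergence free, satisfy \eqref{bc}, and obey
\begin{equation}\label{els}
\p_tz^\pm\mp B\cdot\nabla z^\pm\pm Sz^\mp+z^\mp\cdot\nabla z^\pm+\nabla p=\ep\Delta z^\pm,\qquad z^\pm|_{t=0}=z_0^\pm .
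\end{equation}
Let $H$ be the space of divergence-free $L^2$ fields tangent to the wall. Let $P$ be the orthogonal projection onto $H$, let $Q=1-P$, and put $\cH=H\times H$. The bracket $[B,z^\pm]=B\cdot\nabla z^\pm-Sz^\pm$ is divergence free and tangent to the wall, and by \eqref{bc} so is $\Delta z^\pm$. Hence \eqref{els} becomes, for $z=(z^+,z^-)$,
\begin{equation}\label{proj}
\begin{gathered}
\p_tz=\cL z-\cN(z)+\ep\Delta z,\qquad \cN(z)^\pm=P(z^\mp\cdot\nabla z^\pm),\\
(\cL z)^\pm=\pm B\cdot\nabla z^\pm\mp Sz^\mp-QS(z^+-z^-)=\pm[B,z^\pm]+PS(z^+-z^-).
\end{gathered}
\end{equation}
A \emph{trapped mode} is an eigenfunction of $\cL$ in the complexification of $\cH$. Our second assumption is
\begin{equation}\tag{H2}\label{H2}
\text{there is no trapped mode.}
\end{equation}

We next define the function spaces. Under \eqref{H1} each field line crosses the compact surface $\Sigma=\{\phi=0\}$ exactly once. We label a point of $\overline\Omega$ by $(s,\alpha)\in\R\times\Sigma$ if the flow of $B$ carries $\alpha$ to it in time $s$. It is shown in Appendix \ref{geom} that this change of variables and its inverse have bounded derivatives of all orders, and that for some $\lambda>0$
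\begin{equation}\label{Sdecay}
|S|\le\sigma(s):=C_0e^{-\lambda|s|},\qquad |\nabla^kS|\le C_ke^{-\lambda|s|}.
\end{equation}
We take $\lambda$ no larger than the constant $\lambda_0$ of Lemma \ref{pres}, fix $0<\gamma\le\lambda/8$, and set
\[
\vt_\pm=e^{\pm\gamma s}+e^{\pm4\gamma s},\qquad \vt z=(\vt_+z^+,\vt_-z^-).
\]
Let $Z_0=B\cdot\nabla=\p_s$. Let $Z_1,\dots,Z_N$ be vector fields in the variable $\alpha$ which generate the smooth vector fields on $\Sigma$ tangent to $\p\Sigma$. All of them commute with $Z_0$. We write $Z^\beta$ for a product of $|\beta|$ of the fields $Z_0,\dots,Z_N$, acting on Cartesian components, and
\[
\|f\|_{k,\rho}^2=\sum_{|\beta|\le k}\|\rho Z^\beta f\|_{L^2}^2,\qquad |f|_{k,\rho}=\sum_{|\beta|\le k}\|\rho Z^\beta f\|_{L^\infty}.
\]
The weight $\rho$ is omitted when it equals $1$, so that $\|\cdot\|_k$ is the usual norm of $H^k_{co}(\Omega)$. Our main result reads as follows.

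\begin{theo}\label{th1}
Let $m\ge20$ and let $\Omega$ be a pipe satisfying \eqref{H1} and \eqref{H2}. There are positive constants $\delta_0,\ep_0,c_0,C$ with the following property. Suppose that $z_0\in\cH$, that $n\times\curl z_0^\pm=0$ on $\p\Omega$, and that
\[
\delta:=\|z_0\|_{H^m}+\|\vt z_0\|_{H^m}\le\delta_0 .
\]
Then for every $\ep\in[0,\ep_0]$ the system \eqref{els} has a unique solution $z^\ep\in L^\infty(0,\infty;H^1\cap W^{1,\infty})$, and for all $t\ge0$
\begin{align}
\|z^\ep(t)\|_m+\|\nabla z^\ep(t)\|_{L^2\cap L^\infty}&\le C\delta,\label{unif}\\
\|z^\ep(t)\|_{m,\vt}+\|\vt\nabla z^\ep(t)\|_{L^2\cap L^\infty}&\le C\delta e^{-c_0t}.\label{decay}
\end{align}
Conversely, if \eqref{H1} holds and \eqref{H2} fails, then no such constants exist, even for $\ep=0$ alone.
\end{theo}

\begin{rema}
The weights are bounded below on bounded sets. So \eqref{decay} says that every bounded part of the pipe returns to equilibrium at an exponential rate independent of $\ep$. The scaling $(u,b)\mapsto\Lambda(u,b)(\Lambda t,x)$ gives a large data statement: data of any finite size $\delta$ generate global solutions near the strong field $\Lambda B$, for all $\Lambda\ge\delta/\delta_0$ and $0\le\ep\le\Lambda\ep_0$.
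\end{rema}

The second result provides pipes to which Theorem \ref{th1} applies.

\begin{theo}\label{th2}
{\rm(i)} There is $c_*>0$, depending only on $D$ and on bounds for $D\Psi$ and $(D\Psi)^{-1}$, such that \eqref{H1} and \eqref{H2} hold whenever $\|\nabla B\|_{L^\infty}<c_*\inf_\Omega B\cdot\nabla\ell$. In particular they hold in every straight pipe $\R\times D$.

{\rm(ii)} Let $\Gamma:\R\to\R^3$ be any smooth embedded curve of unit speed, and let $M(r):\R^2\to\Gamma'(r)^\perp$ be any smooth family of linear isomorphisms. Assume that $\Gamma'$ and $M$ are constant near $+\infty$ and near $-\infty$. Then for all large $L$ the pipe defined by
\[
\Psi_L(\ell,\xi)=L\,\Gamma(\ell/L)+M(\ell/L)\xi
\]
satisfies \eqref{H1} and \eqref{H2}.
\end{theo}

\begin{rema}
After a dilation, the pipe in (ii) is a thin tube around the fixed curve $\Gamma$. The curve may be knotted, and the field strength may vary along it by an arbitrarily large factor. Thus $B$ is not a small perturbation of a constant field, and the total linear coupling $\int|S|\,ds$ along a field line can be as large as one likes.
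\end{rema}

It is asked in \cite{GWYY} for convergence rates that are independent of time. Our third result gives such rates for the full limit to ideal MHD. We denote by $e^{r\Delta}$ the heat semigroup on $H$ with the boundary condition \eqref{bc}.

\begin{theo}\label{th3}
In the setting of Theorem \ref{th1}, for all $t\ge0$,
\begin{gather}
\|z^\ep(t)-z^0(t)\|_{L^2}\le C\delta\sqrt{\ep t},\qquad
\|z^\ep(t)-z^0(t)\|_{0,\vt}\le C\delta\sqrt\ep\,e^{-c_0t/2},\label{rate}\\
\|z^\ep(t)-e^{\ep t\Delta}z^0(t)\|_{L^2}\le C\delta\,\ep^{\frac12-\frac1{2m}}.\label{rate2}
\end{gather}
Moreover, the ideal solution scatters: there are $z^\pm_\infty\in L^2$ such that
\begin{equation}\label{scat}
\|z^{0,\pm}(t,s,\alpha)-z^\pm_\infty(s\pm t,\alpha)\|_{L^2}\le C\delta e^{-c_0t}.
\end{equation}
\end{theo}

\begin{rema}
The proofs use that $u^\ep$ and $b^\ep$ have the same diffusion coefficient and the same boundary condition. Unequal coefficients, wall friction and the no-slip condition are not covered. We also do not know whether a pipe satisfying \eqref{H1} can have a trapped mode at all.
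\end{rema}

Below, $A\lesssim A'$ means $A\le CA'$, and $A\sim A'$ means $A\lesssim A'\lesssim A$. The constants $C$ and $c>0$ depend only on $\Omega$, $m$ and $\gamma$. The $L^2$ inner product is $\langle\cdot,\cdot\rangle$. Section \ref{outline} describes the obstacles and the strategy. Section \ref{global} proves the uniform estimates. Section \ref{asym} treats the limit $\ep\to0$, completes the proof of Theorem \ref{th1} and proves Theorem \ref{th3}. Appendix \ref{ineq} contains the weighted conormal inequalities. Appendix \ref{geom} contains the geometric facts and the proof of Theorem \ref{th2}.

\section{Main difficulties and outline of the proof}\label{outline}

\textbf{Step 1: Reflection of Alfv\'en waves.}
The field $z^+$ moves towards $s=-\infty$ and $z^-$ towards $s=+\infty$. If $B$ is constant, this motion makes $\vt z$ decay, and since $\vt_+\vt_-\ge1$ the nonlinearity is integrable in time. This is the separation mechanism of \cite{BSS}, expressed through exponential weights of the kind introduced by Sattinger \cite{Sa}. In a curved field, the term $Sz^\mp$ converts each wave into the other, and it is not small. We absorb it by a Morawetz multiplier built from the energy and the cross helicity. The pressure then leaves an error which is again not small, but is compact, and \eqref{H2} removes it. This follows the pattern of local energy decay for the wave equation; see \cite{MST}. We put the outcome in the form of a Lyapunov functional, so that it survives the addition of the transport and viscous terms.

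\textbf{Step 2: Reflection inside the boundary layer.}
Because the fields $Z_i$ commute with $B\cdot\nabla$, the same multiplier controls the conormal derivatives. As in \cite{MR,AK}, this requires an $L^\infty$ bound on the vorticity. The maximum principle alone gives only a bound $e^{Ct}$, since it does not see the cancellation between the two waves. We recover the cancellation by showing that a suitably normalized tangential vorticity $\eta$ solves a system with the same symmetric structure as \eqref{els}. The multiplier can then be localized at each distance $h\gtrsim\sqrt\ep$ from the wall, and the viscous dissipation controls the smaller distances. This bounds $\nabla z$ pointwise in the region where reflection takes place.

\textbf{Step 3: The outgoing waves.}
The waves which have left that region need not decay, but only their boundedness is used. All their source terms are controlled by the decaying weighted norms, except for the commutators with $\ep\Delta$. Those are absorbed by the dissipation at lower order.

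\section{Uniform estimates for all time}\label{global}

In this section $0<\ep\le\ep_0$ is fixed, we write $z$ for $z^\ep$, and $\omega^\pm=\curl z^\pm$.

Let $y=y(\alpha)\in[0,1]$ be a smooth defining function of $\p\Sigma$, so that $Z_0y=0$, and put $\nu=\nabla y$. Near the wall we use coordinates $(s,\theta,y)$ with $\theta\in\p\Sigma$, and we extend $\p_y$ to a smooth vector field on $\Sigma$. In the variables $(s,\theta,\log y)$, conormal derivatives become ordinary derivatives. A \emph{box at height $h$} is a cube of fixed size in these variables on which $y\sim h$. Its volume is comparable to $h$.

The symbol $\cZ^kf$ stands for any sum $\sum_{|\beta|\le k}a_\beta Z^\beta f$ whose scalar or matrix coefficients are bounded with all their derivatives, and $\cZ^{-1}f=0$. The vector fields $\p_j-\nu_j\p_y$ and $y\p_j$ are tangent to the wall, hence are combinations of the $Z_i$. Therefore
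\begin{equation}\label{basic}
\begin{gathered}
\p_jf=\nu_j\p_yf+\cZ^1f,\qquad y\nabla f=\cZ^1f,\qquad Z^\beta\nabla f=\nabla Z^\beta f+\cZ^{|\beta|-1}\nabla f,\\
\nu\cdot\p_yv=\cZ^1v\quad\text{if }\dv v=0 .
\end{gathered}
\end{equation}
Let $\chi(y)$ be a cutoff which equals $1$ near the wall and is supported where $\nu\neq0$. Let $\Pi$ be the orthogonal projection onto $\nu^\perp$. We define
\begin{equation}\label{Cdef}
\cC v=\chi|\nu|^{-2}(\curl v)\times\nu=\chi\Pi\p_yv+\cZ^1v,\qquad \eta^\pm=\cC z^\pm .
\end{equation}
By \eqref{basic} and \eqref{bc},
\begin{equation}\label{eta}
\p_yz^\pm=\eta^\pm+\cZ^1z^\pm\quad\text{in }\Omega,\qquad \eta^\pm=0\quad\text{on }\p\Omega .
\end{equation}
We shall work with the three functionals
\[
E(t)=\|z\|_m+\|\omega\|_{L^\infty},\qquad E_\vt(t)=\|z\|_{m,\vt}+\|\vt\omega\|_{L^\infty},\qquad G(t)=\|e^{-2\gamma|s|}\nabla z\|_{L^\infty}.
\]
By Lemma \ref{interp}, $E$ controls $\|\nabla z\|_{L^\infty}+|z|_4$, and $E_\vt$ controls $\|\vt\nabla z\|_{L^\infty}+|z|_{4,\vt}$.

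\medskip\noindent\textbf{Proof of Theorem \ref{th1} for $\ep>0$.}
For fixed $\ep$, \eqref{proj} is a semilinear parabolic system of Navier--Stokes type, and we use its standard local theory. Since $z_0$ satisfies \eqref{bc}, there is a unique local solution which is continuous in $H^3$ and smooth for $t>0$. It can be continued as long as its $H^1$ norm stays bounded. Difference quotients along the flows of the $Z_i$ and bounded truncations of $\vt$ show that the conormal regularity and the weights of the data persist, with bounds that depend on $\ep$. Thus $E$ and $E_\vt$ are continuous, and only a priori estimates are needed.

Suppose that
\begin{equation}\label{ansatz}
E(t)+E_\vt(t)\le\delta_1\qquad\text{on }[0,T].
\end{equation}
We claim that there is $c_1>0$ such that, if $\delta_1$ and $\ep_0$ are small and $\cM f(t)=\int_0^te^{-c_1(t-\tau)}f(\tau)\,d\tau$, then on $[0,T]$
\begin{align}
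\|z(t)\|_{m,\vt}^2&\lesssim e^{-c_1t}\delta^2+\delta_1\cM(E_\vt^2)(t),\label{c1}\\
\cM(G^2)(t)&\lesssim e^{-c_1t}\delta^2+\cM(|z|_{4,\vt}^2)(t),\label{c2}\\
\|\vt\omega(t)\|_{L^\infty}&\lesssim e^{-c_1t}\delta+\sup_{\tau\le t}e^{-c_1(t-\tau)}|z(\tau)|_{1,\vt}+\cM(G+\delta_1E_\vt)(t),\label{c3}\\
\|\vt\nabla z(t)\|_{L^2}&\lesssim e^{-c_1t}\delta+E_\vt(t)+\cM(E_\vt)(t),\label{c4}\\
E(t)+\|\nabla z(t)\|_{L^2}&\lesssim\delta+\int_0^tE_\vt(\tau)\,d\tau .\label{c5}
\end{align}
The constants do not depend on $\ep$, $T$ or $\delta_1$.

Granting these, put $c_0=c_1/4$ and $f^*=\sup_{[0,T]}e^{c_0t}f(t)$. Note that $\cM f\lesssim\cM(f^2)^{1/2}\lesssim e^{-c_0t}f^*$. Then \eqref{c1}--\eqref{c3} give
\[
(\|z\|_{m,\vt})^*\lesssim\delta+\delta_1^{1/2}E_\vt^*,\qquad
(\|\vt\omega\|_{L^\infty})^*\lesssim\delta+(|z|_{4,\vt})^*+\delta_1E_\vt^* .
\]
By Lemma \ref{interp}, $|z|_{4,\vt}\le\kappa\|\vt\omega\|_{L^\infty}+C_\kappa\|z\|_{m,\vt}$ for every $\kappa>0$. Choosing first $\kappa$ and then $\delta_1$ small, we obtain $E_\vt^*\lesssim\delta$. With \eqref{c4} and \eqref{c5}, this proves \eqref{unif} and \eqref{decay} on $[0,T]$. If $\delta_0$ is small, \eqref{ansatz} therefore holds with $\delta_1/2$ in place of $\delta_1$, and the $H^1$ norm is bounded. By continuity, the solution is global and the estimates hold for all $t$. \qed

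\medskip
The rest of this section proves \eqref{c1}--\eqref{c5}. We take $c_1$ smaller than half of each of the finitely many decay rates that occur.

\subsection{Estimate of local energy}

We first construct the multiplier.

\begin{lemm}\label{mult}
Let $\gamma\le a\le a'\le4\gamma$. There are Lipschitz functions $W_\pm(s)\sim(e^{\pm as}+e^{\pm a's})^2$ with $|W_\pm'|\lesssim W_\pm$ such that, for all vectors $f^\pm$ and all matrices $A$ with $|A|\le\sigma(s)$,
\begin{equation}\label{mor}
W_+'|f^+|^2-W_-'|f^-|^2+2(W_+-W_-)f^+\cdot Af^-\ge c\,(W_+|f^+|^2+W_-|f^-|^2).
\end{equation}
\end{lemm}

\begin{proof}
It suffices to arrange that $\pm W_\pm'\gtrsim W_\pm$ and
\begin{equation}\label{disc}
2\sigma|W_+-W_-|\le|W_+'W_-'|^{1/2}.
\end{equation}
Let $g(s)=\exp(4\int_{-\infty}^s\sigma)$ and $C_*=1+\sup g$. For $R>0$ put
\[
w(s)=\exp\big(2a'(s-R)_+-2a(-s-R)_+\big),\qquad W_\pm(s)=(C_*\pm g(s))\,w(\pm s).
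\]
For $|s|<R$ we have $\pm W'_\pm=g'=4\sigma g>0$ and $W_+-W_-=2g$, so \eqref{disc} holds. For $|s|>R$ we have $\pm W_\pm'\ge2aW_\pm$ and $W_+W_-\ge1$, so the right side of \eqref{disc} is at least $2a$. Since $2a'\le\lambda$, the left side is at most $4C_*C_0e^{-\lambda R}$. It remains to take $R$ large.
\end{proof}

The lemma is used as follows. If $A$ is symmetric and $\p_tf^\pm=\pm Z_0f^\pm\mp Af^\mp$, then, because $B$ is divergence free and tangent to the wall, $-\frac d{dt}\sum_\pm\int W_\pm|f^\pm|^2$ is the integral of the left side of \eqref{mor}. From now on $W=(W_+,W_-)$ corresponds to $(a,a')=(\gamma,4\gamma)$, so that $W_\pm\sim\vt_\pm^2$.

Let $\cH_\vt$ be the Hilbert space of pairs $v$ with $\vt v\in L^2$ whose components are divergence free, tangent to the wall and of zero flux through the cross-sections. The operator $[B,\cdot]$ generates transport by the flow of $B$, and the other term in the second formula for $\cL$ in \eqref{proj} is bounded by Lemma \ref{pres}. Hence $\cL$ generates consistent strongly continuous groups $U(t)$ on $\cH$, on $\cH_\vt$, and on
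\[
Y=\{\psi\in\cH:\ e^{\gamma|s|}\psi\in H^1\}.
\]
Since $S$ is symmetric, $\langle\cL v,v\rangle=0$, and $U(t)$ is unitary on $\cH$.

\begin{lemm}\label{lyap}
There are a quadratic form $\cE(v)\sim\|v\|_{0,\vt}^2$ and a bounded set $\mathcal K\subset Y$ such that every strong solution of $\p_tv=\cL v+f$ in $\cH\cap\cH_\vt$ satisfies
\begin{equation}\label{ly}
\frac d{dt}\cE(v)+c\,\cE(v)\le2\langle f,Wv\rangle+C\|v\|_{0,\vt}\sup_{\psi\in\mathcal K}|\langle f,\psi\rangle| .
\end{equation}
\end{lemm}

\begin{proof}
\emph{Decay up to finite rank.} For $v\in\cH_\vt$ let $\nabla q=QS(v^+-v^-)$, and let $\bar q(s)$ be the mean of $q(s,\cdot)$ over $\Sigma$. By \eqref{Sdecay} and Lemma \ref{pres},
\begin{equation}\label{qdec}
\|e^{5\gamma|s|}Sv\|_{L^2}+\|e^{5\gamma|s|}\nabla q\|_{L^2}+\|e^{5\gamma|s|}(q-\bar q)\|_{H^1}\lesssim\|v\|_{0,\vt}.
\end{equation}
Hence $Kv=e^{4\gamma|s|}(q-\bar q)$ defines a compact operator from $\cH_\vt$ to $L^2$. By \eqref{SV}, $|\int W_\pm\nabla q\cdot v^\pm|\lesssim\|Kv\|_{L^2}\|v\|_{0,\vt}$.

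Pairings with test fields separate the points of $\cH_\vt$. By compactness, for each $\kappa>0$ there are therefore finitely many $\varphi_j\in C_c^\infty(\Omega;\R^6)$ with $\|Kv\|_{L^2}^2\le\kappa\|v\|^2_{0,\vt}+\sum_j\langle v,\varphi_j\rangle^2$. We combine this with \eqref{mor} and rescale the $\varphi_j$. For $v$ in the domain of $\cL$ we obtain
\begin{equation}\label{fr}
2\langle\cL v,Wv\rangle\le-c\langle v,Wv\rangle+\sum_j\langle v,\varphi_j\rangle^2 .
\end{equation}
Consequently
\[
\langle U(t)v,WU(t)v\rangle\le e^{-ct}\langle v,Wv\rangle+\sum_j\int_0^t\langle U(\tau)v,\varphi_j\rangle^2d\tau .
\]
The last term is the squared norm of a Hilbert--Schmidt operator applied to $v$. So, in the norm $\langle v,Wv\rangle^{1/2}$, the essential norm of $U(t)$ is at most $e^{-ct/2}$. A semigroup with this property is exponentially stable unless its generator has an eigenvalue with nonnegative real part \cite[Corollary IV.2.11]{EN}.

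\emph{There is no such eigenvalue.} Suppose that $\cL v=\Lambda v$, with $\operatorname{Re}\Lambda\ge0$ and $v$ in the complexification of $\cH_\vt$. Then $(\Lambda\mp\p_s)v^\pm=F^\pm$, where $F^\pm=\mp Sv^\mp-\nabla q$ and $e^{5\gamma|s|}F\in L^2$ by \eqref{qdec}. Since $e^{4\gamma s}v^+\in L^2$,
\[
v^+(s,\alpha)=\int_s^\infty e^{\Lambda(s-s')}F^+(s',\alpha)\,ds',
\]
and $v^-$ is given by the symmetric formula. If $\operatorname{Re}\Lambda>0$, Young's inequality gives $v\in L^2$, and then $v=0$ because $U(t)$ is unitary.

Now let $\operatorname{Re}\Lambda=0$. Up to errors which decay exponentially in $L^2(\Sigma)$, the field $v^\pm$ vanishes as $s\to\pm\infty$ and equals $e^{\pm\Lambda s}a^\pm(\alpha)$ as $s\to\mp\infty$, for some $a^\pm\in L^2(\Sigma)$. The equation and the symmetry of $S$ give
\[
\tfrac12\p_s(|v^+|^2-|v^-|^2)=\operatorname{Re}\big(\nabla q\cdot\overline{(v^++v^-)}\big).
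\]
The right side has integral zero, by \eqref{SV} with $w=1$. Thus $\|a^+\|^2_{L^2(\Sigma)}+\|a^-\|^2_{L^2(\Sigma)}=0$. It follows that $v\in L^2$, and $v=0$ by \eqref{H2}. We conclude that $\|U(t)v\|_{0,\vt}\lesssim e^{-ct}\|v\|_{0,\vt}$ for $t\geq0$.

\emph{The functional.} Set
\[
\cE(v)=\langle v,Wv\rangle+\sum_j\int_0^{T_0}\langle U(\tau)v,\varphi_j\rangle^2d\tau .
\]
Along $\p_tv=\cL v$, the derivative of the second term is $\sum_j\langle U(T_0)v,\varphi_j\rangle^2-\sum_j\langle v,\varphi_j\rangle^2$. The negative sum cancels the last term of \eqref{fr}. The positive one is at most $\frac c2\langle v,Wv\rangle$ if $T_0$ is large. For $v\in\cH$ we have $\langle U(\tau)v,\varphi_j\rangle=\langle v,U(-\tau)P\varphi_j\rangle$. So the contribution of $f$ is bounded as in \eqref{ly}, where $\mathcal K$ is the set of all $U(-\tau)P\varphi_j$ with $0\le\tau\le T_0$.
\end{proof}

\subsection{Estimate of conormal derivatives}\label{conormal}

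We prove \eqref{c1} and the conormal part of \eqref{c5}. Put
\[
I_k=\sum_\pm\sum_{|\beta|=k}\int_\Omega W_\pm|Z^\beta z^\pm|^2,\qquad D_k=\sum_\pm\sum_{|\beta|=k}\int_\Omega W_\pm|\nabla Z^\beta z^\pm|^2 .
\]
For $k=0$ we use Lemma \ref{lyap} with $f=-\cN(z)+\ep\Delta z$. We have $\|\cN(z)\|_{0,\vt}\lesssim\delta_1E_\vt$. For $\psi\in\mathcal K$, \eqref{bc} gives $|\langle\Delta z,\psi\rangle|=|\langle\omega,\curl\psi\rangle|\lesssim D_0^{1/2}$. With Lemma \ref{lap} and $\ep_0$ small, this yields
\begin{equation}\label{k0}
\frac d{dt}\cE(z)+c\,\cE(z)+\frac\ep2D_0\lesssim\delta_1E_\vt^2 .
\end{equation}

Now let $1\le|\beta|=k\le m$ and $F^\pm=z^\mp\cdot\nabla z^\pm-S(z^+-z^-)$. Since $Z^\beta$ commutes with $Z_0$,
\begin{align*}
&(\p_t\mp Z_0+z^\mp\cdot\nabla)Z^\beta z^\pm\pm SZ^\beta z^\mp-\ep Z^\beta\Delta z^\pm\\
&\qquad=\mp[Z^\beta,S]z^\mp-[Z^\beta,z^\mp\cdot\nabla]z^\pm+Z^\beta QF^\pm .
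\end{align*}
We multiply by $2W_\pm Z^\beta z^\pm$, integrate and sum. By \eqref{mor}, the terms with $Z_0$ and $S$ on the left contribute at least $cI_k$. The transport by $z^\mp$ contributes $O(\delta_1I_k)$. The viscous term is covered by Lemma \ref{lap}. Since $\vt_\pm\sigma\lesssim\vt_\mp$, we have by \eqref{Sdecay} and Lemma \ref{prod}
\[
\|[Z^\beta,S]z^\mp\|_{0,\vt_\pm}+\|[Z^\beta,z^\mp\cdot\nabla]z^\pm\|_{0,\vt_\pm}+\|F^\pm\|_{k-1,\vt_\pm}\lesssim\|z\|_{k-1,\vt}+EE_\vt .
\]
By \eqref{pgain}, this also bounds the pressure term. For small $\ep_0$ we arrive at
\begin{equation}\label{kk}
\frac d{dt}I_k+cI_k+\ep D_k\le C\sum_{j<k}(I_j+\ep D_j)+C\delta_1E_\vt^2 .
\end{equation}
For a small fixed $\mu>0$, the sum $X=\cE(z)+\sum_{k=1}^m\mu^kI_k\sim\|z\|^2_{m,\vt}$ satisfies $X'+cX\lesssim\delta_1E_\vt^2$, by \eqref{k0} and \eqref{kk}. This proves \eqref{c1}.

We repeat the computation with $W_\pm$ replaced by $1$, and call the resulting quantities $\tilde I_k$ and $\tilde D_k$. The transport terms now vanish, and so does the pressure term when $k=0$. We have $\|Sz\|_m\lesssim E_\vt$. Since $\vt_+\vt_-\ge1$, Lemma \ref{prod} bounds the nonlinear terms by $CE_\vt^2$. Thus, for $0\le k\le m$,
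\[
\frac d{dt}\tilde I_k+\ep\tilde D_k\le C\ep\Big(\sum_{j<k}\tilde D_j+\sum_{j\le k}\tilde I_j\Big)+CE_\vt\|z\|_m .
\]
Here $\tilde I_j\lesssim\tilde D_{j-1}$ for $j\ge1$. The energy identity $\frac d{dt}\|z\|^2_{L^2}=-2\ep\|\omega\|_{L^2}^2$ gives $\tilde I_0\le\delta^2$. For small $\mu$, the sum $\tilde X=\sum_{k=0}^m\mu^k\tilde I_k$ therefore satisfies
\[
\tilde X'+c\ep\tilde X\lesssim\ep\delta^2+E_\vt\tilde X^{1/2}.
\]
The damping $c\ep$ compensates for the source $\ep\delta^2$ on every time interval. Hence
\begin{equation}\label{unw}
\|z(t)\|_m\lesssim\delta+\int_0^tE_\vt\,d\tau .
\end{equation}

\subsection{Estimate of the boundary layer}\label{layer}

We prove \eqref{c2}. The operator $\cC$ of \eqref{Cdef} annihilates gradients. We apply it to the other terms of \eqref{els} one at a time.

The field $Z_0$ commutes with $\chi\p_y$ and with the $Z_i$. Also $\Pi(Z_0\Pi)\Pi=0$ and $\Pi\eta^\pm=\eta^\pm$. By \eqref{basic},
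\[
\cC Z_0z^\pm=\Pi Z_0\eta^\pm-\chi\Pi(Z_0\Pi)\p_yz^\pm+\cZ^1z^\pm=(Z_0-J)\eta^\pm+\cZ^1z^\pm,
\]
where $J=(Z_0\Pi)\Pi-\Pi(Z_0\Pi)$ is \emph{skew-symmetric}. This is the reason for the factor $|\nu|^{-2}$ in \eqref{Cdef}. Next,
\[
\cC(Sz^\mp)=\Pi S\Pi\,\eta^\mp+\cZ^1_\sigma z^\mp,
\]
where the subscript $\sigma$ means that the coefficients and their derivatives are $O(\sigma)$.

The commutator $[\cC,z^\mp\cdot\nabla]z^\pm$ is a combination of $\cZ^0z^\mp\,\nabla z^\pm$ and of the terms
\[
\p_jz^\mp\cdot\nabla z^\pm=(\nu\cdot\p_jz^\mp)\p_yz^\pm+\p_jz^\mp\,\cZ^1z^\pm,\qquad\text{in which }\nu\cdot\p_jz^\mp=\cZ^1z^\mp .
\]
So it contains no product of two normal derivatives. Finally, $\cC\Delta z^\pm-\Delta\eta^\pm=\cZ^0\nabla\omega^\pm+\cZ^0\omega^\pm$. By \eqref{eta} we have $\omega^\pm=\cZ^0\eta^\pm+\cZ^1z^\pm$ and $\nabla\cZ^1z^\pm=\cZ^1\eta^\pm+\cZ^2z^\pm$. Altogether,
\begin{equation}\label{etaeq}
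\p_t\eta^\pm\mp(Z_0-J)\eta^\pm\pm\Pi S\Pi\,\eta^\mp+z^\mp\cdot\nabla\eta^\pm-\ep\Delta\eta^\pm=R_1^\pm+R_2^\pm+R_3^\pm,
\end{equation}
with
\begin{align*}
R_1^\pm&=\cZ^2z^\pm+\cZ^1_\sigma z^\mp+\cZ^1z^\mp\,\cZ^1z^\pm,\\
R_2^\pm&=\cZ^1z^\mp\,\eta^\pm+\cZ^1z^\pm\,\eta^\mp,\qquad R_3^\pm=\ep\,(\cZ^0\eta^\pm+\cZ^0\nabla\eta^\pm).
\end{align*}

Let $V_\pm\sim e^{\pm4\gamma s}$ be the multiplier of Lemma \ref{mult} with $a=a'=2\gamma$. Let $h_\ep=K_0\sqrt\ep$, where $K_0\geq1$ is chosen below. For $h_\ep\le h\le1$ and $k=0,1,2$ we set
\[
w_\pm=V_\pm(s)\frac h{(h+y)^2},\qquad I^h_k=\sum_\pm\sum_{|\beta|=k}\int w_\pm|Z^\beta\eta^\pm|^2,\qquad D^h_k=\sum_\pm\sum_{|\beta|=k}\int w_\pm|\nabla Z^\beta\eta^\pm|^2,
\]
and $I^h=\sum_kI^h_k$, $D^h=\sum_kD^h_k$. We apply $Z^\beta$ to \eqref{etaeq}, multiply by $2w_\pm Z^\beta\eta^\pm$ and integrate. The following bounds are uniform in $h$ and $K_0$.

\begin{itemize}
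\item The factor $h(h+y)^{-2}$ is constant along field lines, $J$ is skew-symmetric, and $\Pi S\Pi$ is symmetric with norm at most $\sigma$. So \eqref{mor} produces the damping $cI_k^h$. The commutators with $J$ and $\Pi S\Pi$ cost at most $C(I^h_k\sum_{j<k}I^h_j)^{1/2}$, because $V_\pm\sigma^2\lesssim V_\mp$.
\item By Lemma \ref{prod}, $z^\mp\cdot\nabla=\sum a_iZ_i$ with $|a_i|_2\lesssim\delta_1$. Since $|Z_iw_\pm|\lesssim w_\pm$, the transport term and its commutators cost $C\delta_1I^h$.
\item We have $\eta=0$ on the wall and $|\nabla w_\pm|\lesssim w_\pm/h$. So Lemma \ref{lap} applies, with $\ep h^{-2}\le K_0^{-2}$. The term $R_3$ costs $C\ep I^h+C\ep(I^h\sum_{j\le k}D^h_j)^{1/2}$.
\item We have $\int_\Sigma h(h+y)^{-2}d\alpha\lesssim1$, and both $e^{\pm2\gamma s}/\vt_\pm$ and $e^{\pm2\gamma s}\sigma/\vt_\mp$ belong to $L^2(ds)$. Hence $\int w_\pm|Z^\beta R_1^\pm|^2\lesssim|z|_{4,\vt}^2$. For the same reason $I^h(0)\lesssim\delta^2$.
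\item By \eqref{ansatz}, $|\cZ^3z^\mp|\lesssim\delta_1$ and $e^{\pm2\gamma s}|\cZ^3z^\pm|\lesssim\delta_1e^{\mp2\gamma s}$. Hence $R_2$ costs $C\delta_1I^h$.
\end{itemize}
Collecting these bounds, we find
\[
\frac d{dt}I^h_k+cI^h_k+\frac\ep2D^h_k\le C\sum_{j<k}(I^h_j+\ep D^h_j)+C(K_0^{-2}+\delta_1+\ep)I^h+C|z|^2_{4,\vt}.
\]
Let $X^h=\sum_k\mu^kI^h_k$. We fix $\mu$ small, then $K_0$ large, and then take $\delta_1$ and $\ep_0$ small. The result is
\begin{equation}\label{shell}
\frac d{dt}X^h+c\,(X^h+\ep D^h)\lesssim|z|^2_{4,\vt},\qquad X^h\sim I^h,\qquad h_\ep\le h\le1 .
\end{equation}

These integrals control $\eta$ pointwise. On a box at height $h\ge h_\ep$ we have $h(h+y)^{-2}\sim1/h$. So the embedding $H^2\subset L^\infty$ on the cube gives $e^{\pm4\gamma s}|\eta^\pm|^2\lesssim I^h$ there. Away from the wall the same bound holds with $h=1$. For $y\le h_\ep$ we integrate $\p_y\eta$ from the wall and use $H^2\subset L^\infty$ in the variables $(s,\theta)$:
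\[
e^{\pm4\gamma s}|\eta^\pm|^2\lesssim h_\ep\sum_{|\beta|\le2}\int_{y<h_\ep}V_\pm|\nabla Z^\beta\eta^\pm|^2\lesssim h_\ep^2D^{h_\ep}=K_0^2\,\ep D^{h_\ep}.
\]
In view of \eqref{eta},
\[
G^2\lesssim\sup_{h_\ep\le h\le1}X^h+\ep D^{h_\ep}+|z|_{1,\vt}^2 .
\]
Since $2c_1\le c$, integration of \eqref{shell} shows that $\cM(\sup_hX^h)$ and $\cM(\ep D^{h_\ep})$ are both bounded by the right side of \eqref{c2}. This proves \eqref{c2}.

\subsection{Estimate of the vorticity}

Since $Sz^\mp=\sum_kz^\mp_k\nabla B_k$, taking the curl of \eqref{els} gives
\begin{equation}\label{vort}
(\p_t\mp Z_0+z^\mp\cdot\nabla-\ep\Delta)\omega^\pm=R^\pm,\qquad |R^\pm|\lesssim\sigma|\nabla z|+|\nabla z^+||\nabla z^-| .
\end{equation}
We have $\pm Z_0\log\vt_\pm\ge\gamma$, and the derivatives of $\log\vt_\pm$ are bounded. Hence
\[
\big(\p_t\mp Z_0+(z^\mp+2\ep\nabla\log\vt_\pm)\cdot\nabla-\ep\Delta+d_\pm\big)(\vt_\pm\omega^\pm)=\vt_\pm R^\pm,
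\]
with a scalar coefficient $d_\pm\ge\gamma-C(\delta_1+\ep)\ge\gamma/2$. By \eqref{eta}, $\omega^\pm=\cZ^1z^\pm$ on the wall. Moreover $\|\vt R\|_{L^\infty}\lesssim G+\delta_1E_\vt$. The maximum principle, applied to each Cartesian component, gives \eqref{c3}.

Since $\vt_+\vt_-\ge e^{3\gamma|s|}$, we also have $\|R\|_{L^2\cap L^\infty}\lesssim E_\vt$. The maximum principle and the $L^2$ estimate for \eqref{vort}, together with \eqref{curlid}, give
\[
\|\omega(t)\|_{L^\infty}\lesssim\delta+\sup_{\tau\le t}|z(\tau)|_1+\int_0^tE_\vt\,d\tau,\qquad
\|\omega(t)\|_{L^2}\lesssim\delta+\int_0^tE_\vt\,d\tau .
\]
Now \eqref{c5} follows from \eqref{unw}, \eqref{eta} and Lemma \ref{interp} with a small $\kappa$.

Finally, $\|\vt\nabla z\|_{L^2}\lesssim\|\vt\omega\|_{L^2}+E_\vt$ and $\|\vt R\|_{L^2}\lesssim E_\vt+\delta_1\|\vt\nabla z\|_{L^2}$. Multiplying \eqref{vort} by $\vt_\pm^2\omega^\pm$ and using \eqref{curlid}, we get
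\[
\frac d{dt}\|\vt\omega\|^2_{L^2}+\gamma\|\vt\omega\|^2_{L^2}\lesssim E_\vt\|\vt\omega\|_{L^2}.
\]
This proves \eqref{c4}, the last of the claims.

\section{Asymptotic behavior of the global solutions}\label{asym}

\subsection{Convergence to the ideal system}

Let $0<\ep'\le\ep\le\ep_0$ and $v=z^\ep-z^{\ep'}$. Then $v(0)=0$ and $\p_tv=\cL v+f$, where
\[
f^\pm=-P(z^{\ep,\mp}\cdot\nabla v^\pm)-P(v^\mp\cdot\nabla z^{\ep',\pm})+\ep\Delta z^{\ep,\pm}-\ep'\Delta z^{\ep',\pm}.
\]
We apply Lemma \ref{lyap}, using \eqref{unif} and \eqref{decay}. The bracket of $z^{\ep,\mp}$ and $v^\pm$ lies in $H$, so
\[
P(z^{\ep,\mp}\cdot\nabla v^\pm)=z^{\ep,\mp}\cdot\nabla v^\pm-Q(v^\pm\cdot\nabla z^{\ep,\mp}).
\]
After an integration by parts, the first term of $f$ therefore contributes $O(\delta\|v\|_{0,\vt}^2)$ to \eqref{ly}. The second term has weighted norm $O(\delta e^{-c_0t}\|v\|_{L^2})$. In the viscous terms we write $\Delta=-\curl\curl$ and integrate by parts once. They contribute $O(\ep\delta^2e^{-2c_0t})$. For small $\delta_0$ we obtain
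\begin{equation}\label{d1}
\frac d{dt}\cE(v)+c_1\cE(v)\lesssim\delta^2e^{-2c_0t}\big(\|v\|_{L^2}^2+\ep\big).
\end{equation}
In the unweighted estimate, $\cL$ and the transport term drop out. Using $\vt_+\vt_-\ge1$, we find
\begin{equation}\label{d2}
\frac d{dt}\|v\|^2_{L^2}\lesssim\delta e^{-c_0t}\|v\|_{0,\vt}\|v\|_{L^2}+\ep\delta^2 .
\end{equation}
Gr\"onwall's inequality for the sum of \eqref{d1} and \eqref{d2} gives $\|v\|^2_{L^2}\lesssim\ep\delta^2t$. Inserting this in \eqref{d1}, we get $\cE(v)\lesssim\ep\delta^2e^{-c_0t}$.

Thus $z^\ep$ converges in $C([0,T];L^2)$ for every $T$ as $\ep\to0$. The limit $z^0$ inherits \eqref{unif} and \eqref{decay}, and it solves \eqref{proj} with $\ep=0$. For every $\ep\geq0$, uniqueness among Lipschitz $H^1$ solutions follows from the $L^2$ estimate for the difference of two solutions. This completes the direct part of Theorem \ref{th1}. Letting $\ep'\to0$ gives \eqref{rate}.

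\subsection{Approximation on the whole time axis}

We prove \eqref{rate2}. Write $T_r=e^{r\Delta}$ and $w=z^\ep-T_{\ep t}z^0$. Then $w(0)=0$ and
\begin{equation}\label{weq}
\p_tw-\cL w-\ep\Delta w=(T_{\ep t}-1)\cN(z^\ep)+T_{\ep t}\big(\cN(z^0)-\cN(z^\ep)\big)+[\cL,T_{\ep t}]z^0 .
\end{equation}
By the energy estimate, it is enough to bound the right side in $L^1(0,\infty;L^2)$.

By the spectral theorem, the first term is at most $\sqrt{\ep t}\,\|\curl\cN(z^\ep)\|_{L^2}$. Its curl is $z^{\ep,\mp}\cdot\nabla\omega^\pm+O(|\nabla z^{\ep,+}||\nabla z^{\ep,-}|)$, and $Z_i\omega^\pm=\cZ^1\eta^\pm+\cZ^2z^{\ep,\pm}$. So Lemma \ref{prod}, \eqref{decay} and \eqref{shell} with $h=1$ give $\|\curl\cN(z^\ep)\|_{L^2}\lesssim\delta^2e^{-c_0t}$.

By Lemma \ref{prod}, the second term is at most $C\delta e^{-c_0t}\|v\|_{1,\vt}$, where $v=z^\ep-z^0$. Integration by parts gives $\|v\|_{k,\vt}^2\lesssim\|v\|_{k-1,\vt}\|v\|_{k+1,\vt}$. Hence, by \eqref{rate} and \eqref{decay},
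\[
\|v\|_{1,\vt}\lesssim\|v\|_{0,\vt}^{1-1/m}\|v\|_{m,\vt}^{1/m}\lesssim\delta\ep^{\frac12-\frac1{2m}}.
\]

For the commutator, fix $t$ and $g\in\cH$ with $\|g\|_{L^2}=1$. Put $f_r=T_rz^0(t)$ and $g_r=T_{\ep t-r}g$. Since $\cL$ is skew-symmetric,
\[
\frac d{dr}\langle\cL f_r,g_r\rangle=\langle\curl f_r,\curl\cL g_r\rangle+\langle\curl\cL f_r,\curl g_r\rangle .
\]
As in \eqref{vort}, $\curl(\cL f)^\pm=\pm Z_0\curl f^\pm+O(\sigma|\nabla f|)$. The terms with $Z_0$ cancel, so the right side is $O(\|\sigma\nabla f_r\|_{L^2}\|\nabla g_r\|_{L^2})$. We have $\|\nabla g_r\|_{L^2}\lesssim1+(\ep t-r)^{-1/2}$. Applying \eqref{curlid} to $f_r$ and to $\curl f_r$, and then the div--curl inequality, we also have
\[
\|\sigma\nabla f_r\|_{L^2}\lesssim\|\vt f_r\|_{H^1}\lesssim e^{Cr}\|\vt z^0(t)\|_{H^1}\lesssim\delta e^{Cr-c_0t}.
\]
Integration over $0<r<\ep t$ yields $\|[\cL,T_{\ep t}]z^0\|_{L^2}\lesssim\delta\sqrt{\ep t}\,e^{(C\ep-c_0)t}$. For small $\ep_0$, the three bounds are integrable in time, and \eqref{rate2} follows.

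\subsection{Scattering and necessity of the spectral condition}

By \eqref{proj} and \eqref{decay}, $\|(\p_t\mp\p_s)z^{0,\pm}\|_{L^2}\lesssim\delta e^{-c_0t}$. Translation in $s$ preserves volume. So $z^{0,\pm}(t,s\mp t,\alpha)$ converges in $L^2$ at the rate $\delta e^{-c_0t}$. This is \eqref{scat}, and Theorem \ref{th3} is proved.

It remains to prove the converse in Theorem \ref{th1}. Suppose that its conclusion holds for $\ep=0$, and that $\zeta$ is a trapped mode. The eigenvalue of $\zeta$ is purely imaginary, so for some real $\tau$
\[
\Big|\frac d{dt}\big(e^{i\tau t}\langle z^0,\zeta\rangle\big)\Big|=|\langle\cN(z^0),\zeta\rangle|\lesssim\delta^2e^{-2c_0t}\|\zeta\|_{L^2}.
\]
By \eqref{unif} and \eqref{decay}, $z^0(t)$ tends to zero weakly in $L^2$. Hence $|\langle z_0,\zeta\rangle|\lesssim\delta^2\|\zeta\|_{L^2}$. Replacing $z_0$ by $\kappa z_0$ and letting $\kappa\to0$, we see that $\zeta$ is orthogonal to all pairs of divergence-free fields in $C_c^\infty(\Omega)$. These are dense in $\cH$, so $\zeta=0$. This contradiction finishes the proof of Theorem \ref{th1}.

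\appendix
\section{Some weighted conormal inequalities}\label{ineq}

Unless stated otherwise, a \emph{weight} is a positive, locally Lipschitz function $w(s)$ with $|w'|\lesssim w$. Recall that $Q$ projects onto the square integrable gradients, and that fields in $H$ have zero flux. The $L^2$ bound in the first lemma is a form of the classical Saint-Venant principle.

\begin{lemm}\label{pres}
{\rm(i)} Let $w$ be a weight, and let $v$ be divergence free, tangent to the wall and of zero flux. If $\int w\|\nabla q\|_{L^2(\Sigma)}\|v\|_{L^2(\Sigma)}ds<\infty$, then
\begin{equation}\label{SV}
\int_\Omega w\nabla q\cdot v=-\int_\Omega(q-\bar q)\nabla w\cdot v .
\end{equation}

{\rm(ii)} There is $\lambda_0>0$ such that, for every weight with $|\rho'|\le\lambda_0\rho$ and every $F\in L^2$,
\[
\|QF\|_{k,\rho}\lesssim\|F\|_{k,\rho}\quad(0\le k\le m),\qquad\|\rho QF\|_{H^1}\lesssim\|\rho F\|_{H^1}.
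\]

{\rm(iii)} If moreover $w\sim\rho^2$ is a weight, $z\in H$ and $1\le|\beta|=k\le m$, then
\begin{equation}\label{pgain}
\Big|\int_\Omega wZ^\beta QF\cdot Z^\beta z\Big|\lesssim\|F\|_{k-1,\rho}\|z\|_{k,\rho}.
\end{equation}

Part {\rm(i)} and the case $k=0$ of {\rm(ii)} hold in any pipe with $(\ell,D)$ in place of $(s,\Sigma)$. The constants then depend only on $D$ and on bounds for $(D\Psi)^{\pm1}$, and we write $\lambda_1$ for $\lambda_0$.
\end{lemm}

\begin{proof}
(i) If $w$ has compact support, integrate by parts and note that $\int\bar q\,\nabla w\cdot v=0$, because the flux vanishes. The general case follows by a cutoff in $s$ and the Poincar\'e inequality on $\Sigma$.

(ii) Write $F=\nabla q+v$ with $v\in H$. By truncation we may assume that $\rho$ is bounded. By \eqref{SV} and the Poincar\'e inequality, $|\int\rho^2\nabla q\cdot v|\le C\lambda_0\|\rho\nabla q\|_{L^2}\|\rho v\|_{L^2}$. For small $\lambda_0$, expanding $\|\rho F\|_{L^2}^2$ gives the case $k=0$. So far only the product structure has been used, which proves the last assertion. The $H^1$ bound follows from local regularity for the Neumann problem.

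If $Z$ is one of the $Z_i$, then
\begin{equation}\label{lie}
[Z,v]+(\dv Z)v=Zv+\cZ^0v
\end{equation}
is again divergence free and tangent to the wall. Applying $QZ$ to $F=\nabla q+v$, we obtain
\[
ZQF=Q(\cZ^1F+\cZ^0QF)+\cZ^0QF .
\]
The conormal bounds follow by induction on $k$.

(iii) Iterating \eqref{lie}, we write $Z^\beta z=\tilde v+\cZ^{k-1}z$ with $\tilde v\in H$. By \eqref{basic}, the integral equals
\[
-\int Z^\beta q\,\nabla w\cdot\tilde v+\int w\,\cZ^{k-1}\nabla q\cdot\tilde v+\int wZ^\beta\nabla q\cdot\cZ^{k-1}z .
\]
In the first term, $Z^\beta q=\cZ^{k-1}\nabla q$. In the third, we integrate one conormal derivative by parts. All three are then bounded by $C\|\nabla q\|_{k-1,\rho}\|z\|_{k,\rho}$.
\end{proof}

\begin{lemm}\label{interp}
Let $m\ge20$ and $j=\lfloor m/2\rfloor+1$. For a weight $\rho$, a divergence-free field $v$ with $\rho\nabla v\in L^\infty$, and any $\kappa>0$,
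\[
|v|_{j,\rho}\le\kappa\|\rho\curl v\|_{L^\infty}+C_\kappa\|v\|_{m,\rho},\qquad
\|\rho\nabla v\|_{L^\infty}\lesssim\|\rho\curl v\|_{L^\infty}+\|v\|_{m,\rho}.
\]
\end{lemm}

\begin{proof}
Let $g=y\p_yv$. On a box at height $h$ the weight is comparable to a constant $\rho_0$. In the variables $(s,\theta,\log y)$,
\[
\rho_0\|g\|_{C^0}\lesssim h\|\rho\nabla v\|_{L^\infty},\qquad
\rho_0\|g\|_{C^{m-3}}\lesssim\rho_0\|g\|_{H^{m-1}}\lesssim h^{-1/2}\|v\|_{m,\rho}.
\]
With $r=j/(m-3)<2/3$, interpolation gives
\[
\rho_0\|g\|_{C^j}\lesssim h^{1-3r/2}\|\rho\nabla v\|_{L^\infty}^{1-r}\|v\|_{m,\rho}^r .
\]
The power of $h$ is positive. We may therefore integrate in $\log y$, starting from the interior, where the usual Sobolev embedding applies. This yields
\[
|v|_{j,\rho}\lesssim\|v\|_{m,\rho}+\|\rho\nabla v\|_{L^\infty}^{1-r}\|v\|_{m,\rho}^r .
\]
By \eqref{basic} and \eqref{Cdef}, $\nabla v=\cZ^0\curl v+\cZ^1v$. Young's inequality now gives both bounds.
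\end{proof}

\begin{lemm}\label{prod}
Let $v,z\in H$, let $\rho,\rho_1,\rho_2$ be weights with $\rho\lesssim\rho_1\rho_2$, and put $N_\rho(v)=\|v\|_{m,\rho}+\|\rho\curl v\|_{L^\infty}$. Then $v\cdot\nabla=\sum a_iZ_i$ with $|a_i|_{k,\rho}\lesssim|v|_{k+1,\rho}$ for $k<m$, and
\[
\|v\cdot\nabla z\|_{m-1,\rho}+\sum_{|\beta|\le m}\|[Z^\beta,v\cdot\nabla]z\|_{0,\rho}\lesssim N_{\rho_1}(v)N_{\rho_2}(z).
\]
\end{lemm}

\begin{proof}
Let $f=v\cdot\nu$. By \eqref{basic}, $v\cdot\nabla=f\p_y+\sum(\cZ^0v)Z_i$ and $\nabla f=\cZ^1v$. Every $Z^\beta f$ vanishes on the wall. Hardy's inequality therefore gives
\[
\|Z^\beta f/y\|_{0,\rho}\lesssim\|v\|_{|\beta|+1,\rho},\qquad|Z^\beta f/y|_{0,\rho}\lesssim|v|_{|\beta|+1,\rho}.
\]
Since $f\p_y=(f/y)\,y\p_y$ and $Z_iy/y$ is smooth, the first assertion follows.

For the second, use the Leibniz rule. The term $(Z^\beta f)\p_yz$ with $|\beta|=m$ is bounded by $C\|v\|_{m,\rho_1}\|\rho_2\nabla z\|_{L^\infty}$. In every other term which contains $f$, divide the factor containing $f$ by $y$ and multiply the other factor by $y$. Each remaining product then uses $k_1$ conormal derivatives of $v$ and $k_2$ of $z$, with $k_1,k_2\le m$ and $k_1+k_2\le m+2$. The smaller index is at most $\lfloor m/2\rfloor+1$. We bound that factor in $L^\infty$ by Lemma \ref{interp} and the other in $L^2$.
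\end{proof}

\begin{lemm}\label{lap}
Let $0<h\le1$, and let $w>0$ be a function on $\Omega$ with $|\nabla w|\lesssim w/h$. Suppose either that $f=0$ on the wall, or that $h=1$, $f\in H$ and $n\times\curl f=0$ on the wall. Put $I_k=\sum_{|\beta|=k}\int w|Z^\beta f|^2$ and $D_k=\sum_{|\beta|=k}\int w|\nabla Z^\beta f|^2$. Then
\[
2\sum_{|\beta|=k}\int wZ^\beta\Delta f\cdot Z^\beta f\le-D_k+C\sum_{j<k}D_j+Ch^{-2}\sum_{j\le k}I_j .
\]
Furthermore, if $\dv f=0$ and either $n\times f$ or $n\times\curl f$ vanishes on the wall, then
\begin{equation}\label{curlid}
\int w\Delta f\cdot f=-\int\curl f\cdot\curl(wf)\le\int\frac{|\nabla w|^2}{4w}|f|^2 .
\end{equation}
\end{lemm}

\begin{proof}
Formula \eqref{curlid} is an integration by parts. For any vector field $X$ we have $Z_i\dv X=\dv[Z_i,X]+\cZ^0X$. On the wall we also have $[Z_i,X]\cdot\nu=Z_i(X\cdot\nu)+\cZ^0(X\cdot\nu)$. We iterate these identities, starting with the gradient of each component of $f$. This gives
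\[
Z^\beta\Delta f=\dv X_\beta+\cZ^{k-1}\nabla f,\qquad X_\beta=\nabla Z^\beta f+\cZ^{k-1}\nabla f,
\]
with $X_\beta\cdot\nu=(Z^\beta+\cZ^{k-1})(\nu\cdot\nabla f)$ on the wall. After an integration by parts, the interior terms are at most
\[
-\tfrac32D_k+C\sum_{j<k}D_j+Ch^{-2}\sum_{j\le k}I_j .
\]
In the first case there is no boundary term.

In the second case, the boundary condition gives $\nu\cdot\nabla f=\nabla(f\cdot\nu)+\cZ^0f=\nu\,\cZ^1f+\cZ^0f$ on the wall, where $\cZ^1f$ is a scalar. Hence $X_\beta\cdot\nu=\nu\,\cZ^{k+1}f+\cZ^kf$ there, while $\nu\cdot Z^\beta f=\cZ^{k-1}f$. The boundary term is thus
\[
\int_{\p\Omega}w\,(\cZ^{k+1}f\,\cZ^{k-1}f+\cZ^kf\,\cZ^kf).
\]
We integrate once by parts along the wall and use the trace inequality. This bounds the term by $\frac12\sum_{j\le k}D_j+C\sum_{j\le k}I_j$.
\end{proof}

\section{Proof of the geometric statements}\label{geom}

\begin{proof}[\textbf{The field $B$ and the coordinates $(s,\alpha)$}]
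Choose a smooth $\phi_0$ which equals $\ell/|D_\pm|$ for $\pm\ell\ge R_0$. For $\psi$ with compact support in $\overline\Omega$,
\[
-\int_\Omega\nabla\phi_0\cdot\nabla\psi=-\int_{|\ell|<R_0}\nabla\phi_0\cdot\nabla\psi+\frac1{|D_+|}\int_{D_+}\psi-\frac1{|D_-|}\int_{D_-}\psi .
\]
The right side is bounded by the $L^2$ norm of $\nabla\psi$ on $\{|\ell|<R_0\}$. So it equals $\int F\cdot\nabla\psi$ for some $F\in L^2$ supported there, and $B=\nabla\phi_0+QF$ is the required field. It is unique, because the difference of two such fields is a gradient in $H$. Lemma \ref{pres} with the weight $e^{\lambda_1|\ell|}$ and local elliptic regularity show that $B-e_\pm/|D_\pm|$ and all its derivatives are $O(e^{-\lambda_1|\ell|})$ in the ends.

Under \eqref{H1} we have $B\cdot\nabla\phi=|B|^2\sim1$, and $\phi\to\pm\infty$ in the two ends. Thus each field line meets $\Sigma$ once and transversally, and $1+|s|\sim1+|\phi|\sim1+|\ell|$. This gives \eqref{Sdecay}. Since $\nabla^kS$ is integrable along field lines, Gr\"onwall's inequality bounds all derivatives of the flow map $\R\times\Sigma\to\overline\Omega$. Since $\dv B=0$, its Jacobian does not depend on $s$. Hence the inverse also has bounded derivatives, and the volume element is $ds\,d\alpha$ for a fixed smooth measure $d\alpha$ on $\Sigma$.
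\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
(i) Let $b_0=\inf B\cdot\nabla\ell$. The hypothesis gives $b_0>0$, so \eqref{H1} holds. Suppose that $\zeta\in L^2$ solves $\cL\zeta=i\tau\zeta$ with $\tau\in\R$. Set
\[
\nabla q=QS(\zeta^+-\zeta^-),\qquad g=e^{\lambda_1\min(\ell,r)},\qquad I(r)=\int_{\ell<r}e^{\lambda_1\ell}|\zeta|^2 .
\]
We multiply the equation for $\zeta^\pm$ by $\pm g\overline{\zeta^\pm}$, add, integrate and take real parts. This gives
\[
\frac{\lambda_1b_0}2I(r)\le\frac12\int(B\cdot\nabla g)|\zeta|^2\le\int g|S||\zeta|^2+\Big|\int g\nabla q\cdot\overline{(\zeta^+-\zeta^-)}\Big| .
\]
By Lemma \ref{pres}, the last term is at most $C\|g^{1/2}S\zeta\|_{L^2}I(r)^{1/2}$. Since $S=O(e^{-\lambda_1|\ell|})$ and $\zeta\in L^2$, the integral of $g(|S|+|S|^2)|\zeta|^2$ over $\{\ell>r\}$ tends to zero as $r\to\infty$. Therefore
\[
\lambda_1b_0I(r)\le C\|S\|_{L^\infty}I(r)+o(1)\big(1+I(r)^{1/2}\big).
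\]
Here $C$ and $\lambda_1$ depend only on $D$ and on bounds for $(D\Psi)^{\pm1}$. With $c_*=\lambda_1/(2C)$ we get $I(r)\to0$. As $I$ is nondecreasing, $\zeta=0$.

(ii) By the tubular neighborhood theorem, $\Psi_L$ is an embedding for large $L$. Its derivatives and $(D\Psi_L)^{-1}$ are bounded uniformly in $L$. Let $A(r)$ be the area of $M(r)D$, and define
\[
X=\frac{\p_\ell\Psi_L}{|D|\,|\det D\Psi_L|},\qquad\phi_0=\int_0^\ell\frac{d\ell'}{A(\ell'/L)} .
\]
By Piola's identity, $X$ is divergence free and tangent to the wall. Both $X$ and $\nabla\phi_0$ equal $(\Gamma'/A)(\ell/L)+O(1/L)$ in every $C^k$, and they coincide in the straight ends. With $F=X-\nabla\phi_0$ we thus have
\[
B=\nabla\phi_0+QF=X-PF .
\]
Lemma \ref{pres} with the weight $e^{-\lambda_1|\ell-a|}$ bounds the $L^2$ norm of $QF$ on $\{|\ell-a|<2\}$ by $C/L$, uniformly in $a$ and $L$. Local elliptic regularity gives $\|QF\|_{C^1}\le C/L$. It follows that $\|\nabla B\|_{L^\infty}=O(1/L)$, while $B\cdot\nabla\ell=1/A(\ell/L)+O(1/L)$. Part (i) applies for large $L$.
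\end{proof}

\end{document}
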